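\documentclass[a4paper,twoside,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nucdim}{\operatorname{dim}_{\operatorname{nuc}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}

\title[Nuclear dimension and polynomial growth]{On the nuclear dimension of $C^*$-algebras of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
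We prove that a simple, separable $C^*$-algebra with a dense $*$-subalgebra of finite Gelfand-Kirillov dimension has nuclear dimension at most 1.
This rests on a regularity theorem which requires neither nuclearity nor simplicity: polynomial growth, and likewise rapid decay, forces a $C^*$-algebra without elementary subquotients to be pure.
In particular, the reduced $C^*$-algebra of every finitely generated $C^*$-simple group with rapid decay has strict comparison and stable rank one.
\end{abstract}

\maketitle

\section{Introduction}

One of the first problems about the nuclear dimension of Winter and Zacharias (\cite{WZ10}) was to find its value on simple $C^*$-algebras.
Enders obtained the value 1 for UCT-Kirchberg algebras with torsion free $K_1$-group (\cite{End15}), and Ruiz, Sims and S{\o}rensen removed the restriction on $K_1$ (\cite{RSS15}).
Today we know that only the values $0$, $1$ and $\infty$ occur for simple, separable $C^*$-algebras (\cite{CETWW21}, \cite{CE20}).
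The Toms-Winter conjecture has also been settled recently (\cite{EHSSTW26}, \cite{OAI26a}).
As a consequence, a non-elementary, simple, separable, nuclear $C^*$-algebra has finite nuclear dimension exactly if it is \emph{pure} in the sense of \cite{Win12}, i.e.\ if its Cuntz semigroup is almost unperforated and almost divisible.
What remains is to decide whether a given algebra is pure.
This is usually done through a model, such as a crossed product, a groupoid or an inductive limit.

In this paper we show that it can be done by counting words in generators.
Say that a unital $C^*$-algebra $A$ has \emph{polynomial growth of degree at most $d$} if every finite subset of $A$ lies arbitrarily close to a subalgebra generated by a self-adjoint subspace $V\ni 1$ with
\[\sup_{n\geq 1}\ n^{-d}\dim V^n<\infty.\]
Here $V^n$ is the span of all products of $n$ elements of $V$. For non-unital $A$ we use the unitization.
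The condition holds for some $d$ whenever $A$ has a dense $*$-subalgebra of finite Gelfand-Kirillov dimension.
Growth conditions for $C^*$-algebras go back to Voiculescu (\cite{Voi90}), and Kirchberg and Vaillant proved that they imply nuclearity (\cite{KV92}).
We prove that a separable $C^*$-algebra of polynomial growth without elementary subquotients is $\mathcal{Z}$-stable and has nuclear dimension at most 1 (Theorem \ref{main}).
Among the unital, simple, separable, infinite-dimensional $C^*$-algebras in the UCT-class, those of polynomial growth turn out to be precisely the stably finite classifiable ones (Corollary \ref{classifiable}).
Earlier results which derive regularity from growth concern groups and their actions, see \cite{EM18}, \cite{DZ23} and \cite{Nar22}.

The main work lies in the proof of pureness (Theorem \ref{pure}), and this applies well beyond nuclear $C^*$-algebras.
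It covers every algebra without elementary subquotients which has the rapid decay property of Haagerup and Jolissaint (\cite{Haa79}, \cite{Jol90}) with respect to a trace.
Amrutam, Gao, Kunnawalkam Elayavalli and Patchell established strict comparison for the reduced $C^*$-algebras of free groups and of many other groups by combining rapid decay with a quantitative freeness property of the group (\cite{AGKP25}).
Ozawa then removed rapid decay under a dynamical hypothesis (\cite{Oza25}).
Our result removes the freeness instead: for a simple $C^*$-algebra, rapid decay is already enough (Corollary \ref{groups}).

The method differs from these predecessors in that no model and no free independence is available.
We first solve the comparison and divisibility problems up to an error which is small in trace.
We do this by a randomized iteration in which, for a parameter $k$, each step raises the degree of the polynomials involved by a fixed power of $k$, but lowers the error by a much higher power of $k$.
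After many steps, a polynomial bound of the operator norm by a trace norm shows that the error is small in norm.
The iteration for comparison is modelled on augmenting paths for matchings (cf.\ \cite{LN11}, \cite{DZ23}).
The one for divisibility uses a smooth version of Cuculescu's stopping time construction (\cite{Cuc71}).

\bigskip

We begin with the property through which both growth and rapid decay enter.

\begin{definition}\label{tame}
Let $\cU$ be the universal unital $C^*$-algebra generated by finitely many self-adjoint contractions, and let $d\in\mathbb{N}$.
A unital $*$-homomorphism $\pi\colon\cU\rightarrow A$ is called $d$-tame if there are a constant $C$ and tracial states $\tau_1,\tau_2,\ldots$ on $\cU$ such that
\[\|\pi(y)\|\leq Cn^d\,\tau_n(y^*y)^{1/2}\]
for every $n\geq1$ and every polynomial $y$ of degree at most $n$ in the generators.
A unital $C^*$-algebra $A$ has weak rapid decay of order $d$ if every finite subset of $A$ lies arbitrarily close to the image of a $d$-tame homomorphism, with any number of generators.
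For non-unital $A$ we require this of the unitization.
\end{definition}

The traces $\tau_n$ need not factor through $\pi$, and so the property passes to quotients.
In section \ref{section approximation} we deduce it from polynomial growth and explain how it converts tracial estimates into norm estimates.
Comparison is proved in section \ref{section comparison} and divisibility in section \ref{section divisibility}.
Section \ref{section main} contains the main results, followed by remarks on what is left open.

\section{Polynomial approximations in $\cU$}\label{section approximation}

Suppose that $A$ is generated by a finite-dimensional self-adjoint subspace $V\ni1$.
One says that $A$ has \emph{rapid decay} with respect to a tracial state $\tau$ if there are $C$ and $d$ with $\|x\|\leq Cn^d\tau(x^*x)^{1/2}$ for all $n$ and all $x\in V^n$.
This implies weak rapid decay, with $\tau_n=\tau\circ\pi$.
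For polynomial growth the traces have to vary with $n$.
The first half of the next proof is the determinant argument of Kiefer and Wolfowitz (\cite{KW60}).

\begin{proposition}\label{growth}
A $C^*$-algebra of polynomial growth of degree at most $d$ has weak rapid decay of order $d$.
\end{proposition}

\begin{proof}
Let $V$ be spanned by $1$ and finitely many self-adjoint contractions $a_i$, with $\dim V^n\leq Cn^d$.
We show that the map $\pi$ which sends the generators of $\cU$ to the $a_i$ is $d$-tame.
Fix $n$ and a basis $e_1,\ldots,e_N$ of $V^n$.
Choose a state $\omega$ on $A$ for which the matrix $G(\omega)=(\omega(e_i^*e_j))_{ij}$ has maximal determinant.
This determinant is positive, since some state is faithful on $C^*(V)$.
Differentiating along the segment towards another state $\omega'$ gives $\operatorname{Tr}(G(\omega)^{-1}G(\omega'))\leq N$, and hence $G(\omega')\leq NG(\omega)$.
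Therefore $\|x\|^2\leq N\omega(x^*x)$ for $x\in V^n$.

Let $\xi$ be the GNS-vector of $\omega$.
Compressing the $a_i$ to the $N$-dimensional space $V^n\xi$ defines a representation $\sigma\colon\cU\rightarrow M_N$.
It satisfies $\sigma(y)\xi=\pi(y)\xi$ for every polynomial $y$ of degree at most $n$.
With $\tau_n=\frac1N\operatorname{Tr}\circ\,\sigma$ we obtain
\[\|\pi(y)\|^2\leq N\|\sigma(y)\xi\|^2\leq N^2\tau_n(y^*y).\qedhere\]
\end{proof}

Until the end of section \ref{section divisibility}, $A$ is a unital $C^*$-algebra with weak rapid decay of order $d$.
We write $\cV=M_\ell(\cU)$, where $\ell$ is arbitrary, and apply $\pi$ entrywise to matrices.
A tracial state $\tau$ on $\cU$ is extended to $\cV$ as $\operatorname{Tr}\otimes\tau$, and $\|\cdot\|_q$ denotes the associated $L^q$-seminorm.
We fix smooth functions $\chi_1,\ldots,\chi_6\colon\mathbb{R}\rightarrow[0,1]$ with
\[\chi_i(t)=0\ \text{ for }t\leq\tfrac i8,\qquad\chi_i(t)=1\ \text{ for }t\geq\tfrac{i+1}8,\]
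so that $\chi_i\chi_j=\chi_j$ for $i<j$.

\begin{definition}
For a rectangular matrix $y$ over $\cU$, let $\dist_t(y)$ be the distance from $y$ to the matrices whose entries are polynomials of degree at most $t$.
We put
\[L(y)=\sup_{t>0}\ t^{d+1}\dist_t(y)\]
and call $y$ smooth if $L(y)<\infty$.
\end{definition}

Clearly, $L$ is a $*$-invariant seminorm on the smooth matrices of a given size.
It satisfies $L(y\oplus z)\leq\max\{L(y),L(z)\}$, and normalized partial traces do not increase it.
It also behaves like a differential seminorm (cf.\ \cite{BC91}), with constants independent of the size of the matrices.

\begin{lemma}\label{calculus}
There is $D_0$, depending only on $d$, such that the following holds for all $K\geq2$ and all matrices $y,z$ over $\cU$ of norm at most $K$.
\begin{enumerate}
\item If $yz$ is defined, then $L(yz)\leq K^{D_0}\max\{L(y),L(z)\}$.
\item If $y$ is self-adjoint and $f\in C^\infty(\mathbb{R})$ is bounded by $K$ together with its first $d+5$ derivatives, then $L(f(y))\leq K^{D_0}L(y)$.
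\end{enumerate}
\end{lemma}

\begin{proof}
Let $y',z'$ be best approximations of degree at most $t/2$.
Then $\|y'\|\leq2\|y\|$ and $yz-y'z'=(y-y')z+y'(z-z')$. Hence
\begin{equation}\label{leibniz}
L(yz)\leq2^{d+2}\big(L(y)\|z\|+\|y\|L(z)\big),
\end{equation}
which gives (1).
For (2) let $y_1=y/K$, and let $C$ denote constants depending only on $d$.
By \eqref{leibniz} we have $L(y_1^n)\leq2^{(d+3)n}L(y_1)$, so $L(e^{isy_1})\leq CL(y_1)$ for $|s|\leq1$.
Also $L(e^{2isy_1})\leq2^{d+3}L(e^{isy_1})$, and therefore $L(e^{isy_1})\leq C(1+|s|)^{d+3}L(y_1)$ for all real $s$.
Now $f(y)=g(y_1)$, where $g$ is the product of $t\mapsto f(Kt)$ with a fixed bump function equal to $1$ on $[-1,1]$.
Since $\int|\hat g(s)|(1+|s|)^{d+3}\,ds\leq CK^{d+6}$, the claim follows by Fourier inversion.
\end{proof}

We will use the lemma in the following form.
Let $k\geq2$, and suppose that some matrices are built from given ones in a bounded number of steps.
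Each step may be a product, an adjoint, a direct sum, a normalized partial trace, a convex combination, a sum or concatenation of polynomially many terms, or an application of functional calculus.
If all norms and all derivatives involved are bounded polynomially in $k$, then the largest value of $L$ grows by a factor of at most $k^D$, where the integer $D$ does not depend on $k$.

The next lemma is the only place where the inequality of Definition \ref{tame} is used.

\begin{lemma}\label{transfer}
Let $\pi$ be $d$-tame, $\mathcal{Y}\subseteq\cV$, $C_0>0$, and let $\Lambda\geq2$ be an integer.
Suppose that for every tracial state $\tau$ on $\cU$ and every $j\in\mathbb{N}$ there is $y\in\mathcal{Y}$ with
\[L(y)\leq C_0\Lambda^j\qquad\text{and}\qquad\tau(y^*y)\leq C_0\Lambda^{-5dj}.\]
Then $\inf_{y\in\mathcal{Y}}\|\pi(y)\|=0$.
\end{lemma}

\begin{proof}
The inequality of Definition \ref{tame} persists for polynomial matrices, since $\|\pi(y)\|^2\leq\sum_{i,i'}\|\pi(y_{ii'})\|^2$.
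Applying it to a best approximation of degree at most $n$ of an arbitrary $y\in\cV$ gives
\[\|\pi(y)\|\leq Cn^d\tau_n(y^*y)^{1/2}+(C\sqrt\ell+1)\,n^{-1}L(y).\]
Take $n=\Lambda^{2j}$, choose $y$ for $\tau_n$ and $j$, and let $j\rightarrow\infty$.
\end{proof}

Finally, we need to lift data from $A\otimes\K$ to smooth matrices.
As usual, $\precsim$ denotes Cuntz subequivalence.

\begin{lemma}\label{lifting}
Let $b\in(A\otimes\K)_+$ and $\delta>0$.
Let $x_1,\ldots,x_J$ be rows of length $N$ and of norm less than $1$, with entries in $\overline{b(A\otimes\K)}$.
Then there are $\ell$, a $d$-tame map $\pi\colon\cU\rightarrow A$ and smooth contractions $\hat x_j\in M_{1,N}(\cV)$ such that $\|\pi(\hat x_j)-x_j\|<\delta$ for all $j$ and $\sum_j\pi(\hat x_j\hat x_j^*)\precsim b$.
\end{lemma}

\begin{proof}
Assume $\|b\|\leq1$. For $\beta=b^{1/n}$ with $n$ large, $\chi_4(\beta)x_j$ is close to $x_j$.
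Choose $\ell$, $\pi$ and polynomial matrices $\beta'=\beta'^*$ and $x_j'$ whose images are close to $\beta$ and $x_j$.
Then $\pi(\chi_4(\beta'))\precsim b$, and $x_j''=\chi_4(\beta')x_j'$ is smooth with $\pi(x_j'')$ close to $x_j$.
In particular we may assume $\|\pi(x_j'')\|^2<\vartheta<1$ for all $j$.
Put $\hat x_j=\nu(x_j''x_j''^*)x_j''$, where $\nu$ is a smooth $[0,1]$-valued function with $\nu=1$ on $[0,\vartheta]$ and $t\nu(t)^2\leq1$.
This is a contraction with the same image as $x_j''$.
\end{proof}

\section{Comparison by traces}\label{section comparison}

In this section we show that a sufficiently large gap in rank implies Cuntz subequivalence.
An inequality between ranks gives a random element which implements the subequivalence on average.
Our task is to turn it into a single element which does so exactly.

All random elements take finitely many values, each with positive probability.
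Properties such as smoothness refer to all of these values, and $L$ denotes the maximum over them.
A \emph{random phase} is uniformly distributed on $\{\pm1,\pm i\}$ and independent of everything else.
For random phases $\omega_n$ and elements $z_{nn'}$ with $z_{nn'}^*=z_{n'n}$, averaging over the phases gives
\begin{equation}\label{phases}
\E\Big(\sum_{n\neq n'}\overline{\omega}_n\omega_{n'}z_{nn'}\Big)^2=\sum_{n\neq n'}z_{nn'}z_{nn'}^*.
\end{equation}
Throughout this section, $f$ is the operator monotone function $f(t)=t/(t+\frac1{100})$ on $[0,\infty)$. It satisfies
\begin{equation}\label{resolvent}
f(T)-f(H)=\tfrac1{100}\big(T+\tfrac1{100}\big)^{-1}(T-H)\big(H+\tfrac1{100}\big)^{-1}.
\end{equation}

\begin{lemma}\label{sharpening}
Let $G_1,\ldots,G_M$ be independent random elements of a $C^*$-algebra.
Put $H=\sum_n\E\,G_n^*G_n$ and $\gamma=\|\sum_n\E\,G_nG_n^*\|$, and suppose that $H\leq1$ and
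\[\gamma+\Big\|\sum_n\E\big(G_n^*G_n-\E\,G_n^*G_n\big)^2\Big\|\leq10^{-7}.\]
Let $\bar G=\sum_n\omega_nG_n$ with random phases $\omega_n$, and let $G=\bar G(\frac1{100}+\bar G^*\bar G)^{-1/2}$.
Then $\|G\|<1$, $\E\,GG^*\leq100\gamma$ and $\|\E\,G^*G-f(H)\|\leq\frac1{20}$.
\end{lemma}

\begin{proof}
Let $T=\bar G^*\bar G$.
The first two claims follow from $G^*G=f(T)$ and $GG^*\leq100\,\bar G\bar G^*$.
By independence and \eqref{phases},
\[\E(T-H)^2=\sum_n\E\big(G_n^*G_n-\E\,G_n^*G_n\big)^2+\sum_{n\neq n'}\E\,G_n^*G_{n'}G_{n'}^*G_n\leq10^{-7},\]
because the last sum is at most $\gamma H$.
For a unit vector $\xi$ in a faithful representation, \eqref{resolvent} now gives $\E\|(f(T)-f(H))\xi\|\leq100\cdot10^{-7/2}<\frac1{20}$.
\end{proof}

\begin{proposition}\label{matching}
There is $c\in(0,10^{-8}]$, depending only on $d$, with the following property.
If $\pi$ is $d$-tame and $x$ is a smooth random contraction in $\cV$ with $\E\,xx^*\leq c$, then
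\[\pi\big((\E\,x^*x-\tfrac34)_+\big)\precsim\pi(\E\,xx^*).\]
\end{proposition}

\begin{proof}
An integer $k\geq2$ and the constant $c\leq10^{-8}$ will be chosen at the end, in this order.
Put $\eta=1/(24k^2)$ and choose smooth real functions $\kappa,\varphi,\psi,g$ such that on $[0,\infty)$
\begin{itemize}
\item $0\leq\kappa\leq1$, with $\kappa=0$ on $[0,\eta/2]$ and $\kappa=1$ on $[\eta,\infty)$;
\item $\varphi(t)^2+t\psi(t)^2=1$, with $\varphi=1$ on $[0,\eta/4]$ and $\varphi=0$ on $[\eta/2,\infty)$;
\item $0<g\leq2\eta^{-1/2}$ and $tg(t)^2\leq1$, with $tg(t)^2=1$ for $t\geq\eta$.
\end{itemize}
We obtain them by rescaling fixed functions, so that their derivatives are bounded polynomially in $k$.
Let
\[h=\E\,x^*x,\qquad u=\chi_4(h),\qquad w=\chi_5(h),\qquad\cD=\{y\in\cV:uy=yu=y\}.\]
Then $\cD$ is a $C^*$-subalgebra containing $w$, and $u\leq2h$.
Let $\cR$ be the closed right ideal of $\cV$ generated by the values of $x$.

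A \emph{configuration} consists of elements $X,s\in\cV$, a random contraction $G$ in $\cV$ and an element $B\in\cV_+$ such that
\begin{enumerate}
\item[(a)] $X^*X+s^*s\leq1$, $Xu=X$, and $s=(1-w)r$ for an invertible $r\in1+\cD$;
\item[(b)] $X\in\cR$, $G\in\cR$ and $\kappa(XX^*)G=0$;
\item[(c)] $\E\,GG^*\leq200c$ and $\E\,G^*G\geq u-\frac1{10}-B$.
\end{enumerate}
Its \emph{defect} is the positive contraction $e=1-X^*X-s^*s$, which lies in $\cD$.
One should think of $X$ as a partial matching, and of $G$ as a random way of reaching the room which $X$ has left free.

It suffices to find a configuration with $\|\pi(e)\|<1$.
Indeed, with $X_1=Xr^{-1}$ the element $\pi(X_1^*X_1+(1-w)^2)$ is then invertible.
Since $1-w$ annihilates $z=(h-\frac34)_+$, a positive multiple of $\pi(z^2)$ lies below $\pi(zX_1^*X_1z)$.
Hence $\pi(z)\precsim\pi(X_1X_1^*)\precsim\pi(\E\,xx^*)$.

\medskip
\emph{Step 1: Obtaining condition (c).}
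Suppose that $G'$ is a random element of norm at most $2$ and that $B'\geq0$, with
\begin{equation}\label{rough}
\E\,G'G'^*\leq2c,\qquad\tfrac9{10}h-B'\leq\E\,G'^*G'\leq1.
\end{equation}
Apply Lemma \ref{sharpening} to $M=10^9$ independent copies of $M^{-1/2}G'$, which is possible since $2c+16/M\leq10^{-7}$.
With $H=\E\,G'^*G'$ put $B=f(H+B')-f(H)\geq0$.
Since
\[f(H+B')\geq f(\tfrac9{20}u)\geq f(\tfrac9{20})u\geq u-\tfrac1{20},\]
the resulting $G$ and this $B$ satisfy (c).
By \eqref{resolvent} we have $\tau(B)\leq100\tau(B')$ for every tracial state $\tau$.
The values of $G$ lie in the right ideal generated by those of $G'$.

Taking $G'=x$ and $B'=0$ gives an initial configuration with $X=0$, $s=1-w$ and $B=0$.
Now fix a tracial state $\tau$ on $\cU$ and a configuration, and put
\[\varepsilon=\tau(e^2),\qquad\lambda=\tau(B).\]
We construct a new configuration, whose data are marked by a tilde.

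\medskip
\emph{Step 2: Enlarging $X$.}
Let $G_1,\ldots,G_k$ be independent copies of $G$, let $\omega_i$ be random phases, and put
\[Z=\sum_{i=1}^k\omega_iG_ie,\qquad X'=\kappa(XX^*)X+Z,\qquad P=X'^*X'+s^*s,\]
\[\tilde X=X'g(P),\qquad\tilde s=sg(P).\]
We have $X'u=X'$, so $P\in1+\cD$, and $g(P)$ is an invertible element of $1+\cD$.
Thus (a) holds and $\tilde X\in\cR$.
The new defect $\tilde e=1-Pg(P)^2$ satisfies $\tilde eP\tilde e\leq\eta\tilde e^2$.

Write $Z^*Z=\sum_ieG_i^*G_ie+\Delta$.
The two summands of $X'$ have orthogonal ranges by (b), so
\[P\geq1-e-\eta+\sum_ieG_i^*G_ie+\Delta.\]
As $1-e^2\leq2(1-e)$, the positive contractions $Y_i=e(1-G_i^*G_i)e$ satisfy $1-Y_i\leq2(P+\eta-\Delta)$. Therefore
\[\|(1-Y_i)\tilde e\|_2^2\leq\tau(\tilde e(1-Y_i)\tilde e)\leq4\eta\|\tilde e\|_2^2+2\|\tilde e\|_2\|\Delta\|_2.\]
Let $\Pi=Y_k\cdots Y_1$.
If $\|\Delta\|_2\leq\eta\|\tilde e\|_2$, a telescoping sum gives $\|\tilde e-\Pi\tilde e\|_2\leq k\sqrt{6\eta}\,\|\tilde e\|_2=\frac12\|\tilde e\|_2$.
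So in every case
\begin{equation}\label{defect}
\|\tilde e\|_2^2\leq4\|\Pi\|_2^2+\eta^{-2}\|\Delta\|_2^2.
\end{equation}

By (c) and $ue=e$ we have $\E\,Y_i^2\leq\E\,Y_i\leq\frac1{10}e^2+eBe$.
Integrating out $Y_k,\ldots,Y_1$ one at a time yields $\E\|\Pi\|_2^2\leq10^{-k}\varepsilon+2\lambda$.
By \eqref{phases} and (c),
\[\E\|\Delta\|_2^2=\sum_{i\neq i'}\E\,\tau(eG_i^*G_{i'}e^2G_{i'}^*G_ie)\leq200ck^2\varepsilon.\]
In view of \eqref{defect} we can fix values of the $G_i$ and $\omega_i$ for which
\begin{equation}\label{recursion1}
\tilde\varepsilon\leq\big(4\cdot10^{-k}+200ck^2\eta^{-2}\big)\varepsilon+8\lambda.
\end{equation}
From now on $Z$, $P$, $\tilde X$ and $\tilde s$ are not random.

\medskip
\emph{Step 3: Rerouting $G$.}
Put $F=\varphi(\tilde X\tilde X^*)$ and $U=\tilde X^*\psi(\tilde X\tilde X^*)$.
Then $F^2+U^*U=1$ and $uU=U$.
With $x$, $G$ and a random phase $\omega$ independent, let
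\[G'=Fx+\omega FGUx.\]
Thus we first apply $x$. Whatever lands in the range of $\tilde X$ is sent back by $U$ and then forward by the old $G$.
We have $\|G'\|\leq2$, $\E\,G'G'^*\leq2c$ and $\kappa(\tilde X\tilde X^*)G'=0$.
Also $G'\in\cR$, because $1-F\in\cR$.

Let $B_1=\E\,G^*(1-F^2)G$.
We have $1-F^2\leq4\eta^{-1}\tilde X\tilde X^*$, and $G^*\tilde X=G^*Zg(P)$ by (b).
Since $\|Z\|_2^2\leq k^2\varepsilon$, it follows that $\tau(B_1)\leq16k^2\eta^{-2}\varepsilon$.
Next,
\[\E\,G'^*G'=\E\,x^*\big(F^2+U^*(\E\,G^*F^2G)U\big)x.\]
This is at most $1$. By (c) and $uU=U$ it is at least $\frac9{10}h-B'$, where
\[B'=\E\,x^*U^*(B+B_1)Ux.\]
The trace property and $\E\,xx^*\leq c$ give $\tau(B')\leq c\,\tau(B+B_1)$.
So \eqref{rough} holds, and Step 1 provides $\tilde G$ and $\tilde B$ which complete the new configuration, with
\begin{equation}\label{recursion2}
\tilde\lambda\leq100c\big(\lambda+16k^2\eta^{-2}\varepsilon\big).
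\end{equation}

\medskip
\emph{Step 4: The choice of constants.}
Let $R=\max\{L(x),L(X),L(s),L(G)\}$.
The formulas for $\tilde X$, $\tilde s$ and $\tilde G$ involve neither $B$ nor $c$.
By Lemma \ref{calculus} we therefore have $\tilde R\leq k^DR$, where $D$ depends only on $d$.
Choose $k$ with $9\cdot10^{-k}\leq k^{-5dD}$.
Then choose $c$ so small that \eqref{recursion1} and \eqref{recursion2} imply
\[\tilde\varepsilon+10^k\tilde\lambda\leq9\cdot10^{-k}\,(\varepsilon+10^k\lambda).\]
Starting from the initial configuration, $j$ repetitions lead to a defect $e$ with $L(e)\leq C_0k^{Dj}$ and $\tau(e^2)\leq C_0k^{-5dDj}$, where $C_0$ depends on neither $\tau$ nor $j$.
By Lemma \ref{transfer}, some configuration satisfies $\|\pi(e)\|<1$.
\end{proof}

Let $T(A)$ denote the set of all lower semicontinuous traces $\varrho\colon(A\otimes\K)_+\rightarrow[0,\infty]$, and let $d_\varrho(a)=\lim_n\varrho(a^{1/n})$ be the associated rank.
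We use the following result of Robert (\cite[Theorem 1]{Rob09}).
If $\varrho(a)\leq\varrho(b)$ for all $\varrho\in T(A)$, then for every $\delta>0$ there are $z_i\in A\otimes\K$ with $\sum_iz_i^*z_i=(a-\delta)_+$ and $\sum_iz_iz_i^*\leq b$, the series converging in norm.

\begin{theorem}\label{comparison}
There is $m\in\mathbb{N}$, depending only on $d$, such that $a\precsim b$ whenever $a,b\in(A\otimes\K)_+$ satisfy $m\,d_\varrho(a)\leq d_\varrho(b)$ for all $\varrho\in T(A)$.
\end{theorem}

\begin{proof}
Let $m\geq400/c$, with $c$ as in Proposition \ref{matching}, and assume $\|b\|\leq1$.
It suffices to show $a_0\precsim b$ for $a_0=(a-\epsilon)_+$, $\epsilon>0$.
Choose a positive contraction $a_1\in C^*(a)$ with $a_1a_0=a_0$.

Let $s_0,s_1,\ldots$ be isometries in $\mathcal{M}(A\otimes\K)$ with $\sum_ns_ns_n^*=1$ strictly.
Put $b_0=b$ and $b_n=b^{1/(n+1)}-b^{1/n}$ for $n\geq1$.
Since $\|b_n\|\rightarrow0$, the sum $b'=\sum_ns_nb_ns_n^*$ lies in $A\otimes\K$, and
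\[\varrho(a_1)\leq d_\varrho(a)\leq\tfrac1md_\varrho(b)=\varrho(\tfrac1mb')\qquad(\varrho\in T(A)).\]
Take $z_i$ from Robert's theorem for $a_1$ and $\frac1mb'$.
A suitable finite subfamily of $(s_n^*z_i)_{n,i}$ then consists of elements $G_1,\ldots,G_M\in\overline{b(A\otimes\K)}$ such that $\sum_jG_jG_j^*\leq\frac1m$, and such that $H=\sum_jG_j^*G_j\leq1$ is as close to $a_1$ as we wish.
Lemma \ref{sharpening} turns these constant elements into a random element $x_0$ of $\overline{b(A\otimes\K)}$ with
\[\|x_0\|<1,\qquad\E\,x_0x_0^*\leq\tfrac c4,\qquad a_0(\E\,x_0^*x_0)a_0\geq\tfrac9{10}a_0^2.\]
By Lemma \ref{lifting} there are a $d$-tame $\pi$ and a smooth random contraction $x$ with
\[\pi(\E\,xx^*)\precsim b,\qquad\pi(\E\,xx^*)\leq\tfrac c2,\qquad a_0\,\pi(\E\,x^*x)\,a_0\geq\tfrac45a_0^2.\]
Replace $x$ by $\nu(c^{-1}\E\,xx^*)x$, with $\nu$ as in the proof of that lemma for $\vartheta=\frac12$.
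This does not change $\pi(x)$, and it achieves $\E\,xx^*\leq c$ in $\cV$.
Proposition \ref{matching} now gives $a_0\precsim\pi((\E\,x^*x-\frac34)_+)\precsim b$.
\end{proof}

\section{Divisibility}\label{section divisibility}

Next we construct elements whose rank is an $N$-th of a given one, up to a factor independent of $N$.
This is done by a greedy packing with $N$-tuples, in which only partly formed tuples may be discarded again.

For a contractive row $v=(v_1,\ldots,v_N)$ over $\cV$ we consider the completely positive contractions
\[v[z]=\sum_{\alpha=1}^Nv_\alpha zv_\alpha^*,\qquad v^\sharp[z]=\frac1N\sum_{\alpha=1}^Nv_\alpha^*zv_\alpha\qquad(z\in\cV).\]
The first equals $v(1_N\otimes z)v^*$, and the second is the normalized partial trace of $v^*zv$.
Hence their effect on $L$ is bounded independently of $N$.
For every trace $\varrho\colon\cV_+\rightarrow[0,\infty]$ and $z\geq0$ we have
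\begin{equation}\label{traces}
\varrho(v[z])=N\varrho\big(z^{1/2}v^\sharp[1]z^{1/2}\big)\leq N\varrho(z),\qquad N\varrho(v^\sharp[z])\leq\varrho(z).
\end{equation}

Now let $v$ be a random contractive row, let $\cR$ be the closed right ideal generated by the entries of its values, and put
\[\Phi(z)=\E\,v[v^\sharp[z]],\qquad h=\Phi(1).\]
A \emph{packing} is a finite, possibly empty, list of pairs $(w_j,p_j)$.
Here $w_j$ is a row of length $N$ with entries in $\cR$ and $p_j\in\cV$ is a positive contraction, and we require
\[\sum_jw_j[1]\leq1\qquad\text{and}\qquad p_j\,w_j^\sharp[1]\,p_j\geq\tfrac18p_j^2\quad\text{for all }j.\]
Given a packing, put $Q=\sum_jw_j[\chi_3(p_j)^2]$.
A \emph{move} produces a new list and a \emph{test element} $T$ by the following random rule, where rows are multiplied entrywise.
\begin{enumerate}
\item[(A)] With probability $\frac23$, replace each pair by $(w_j\chi_1(p_j),\chi_2(p_j))$, and let $T=\Phi(Q)$.
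\item[(B)] With probability $\frac13$, replace each pair by $(w_j\chi_3(p_j),\chi_4(p_j))$.
Then sample $v$, put $z=v^\sharp[(1-Q)^2]$, append the pair $((1-Q)v,\chi_1(z))$, and let $T=v[\chi_2(z)]$.
\end{enumerate}

\begin{lemma}\label{moves}
\begin{enumerate}
\item A move produces a packing and a positive contraction $T$, and $\E\,T\geq\frac13(h-\frac38)$.
\item Suppose that $(w_j,p_j)_j$ arises from the empty packing by finitely many moves, and let $p=\bigoplus_jp_j$.
Then there is $\Gamma\in\cV_+$ which dominates each of the test elements of these moves, and such that
\[\varrho(\Gamma)\leq2N\,d_\varrho(p),\qquad N\,d_\varrho(p)\leq8\,d_\varrho(\E\,v[1])\]
for every lower semicontinuous trace $\varrho$ on $\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The second condition for a packing says that the compression of $w_j^\sharp[1]$ to the support of $p_j$ is at least $\frac18$.
It persists for the old pairs because $\chi_1\chi_2=\chi_2$ and $\chi_3\chi_4=\chi_4$.
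For the new pair it reads $\chi_1(z)z\chi_1(z)\geq\frac18\chi_1(z)^2$, which is clear.
In case (A) the sum $\sum_jw_j[1]$ decreases, and in case (B) it becomes $Q+(1-Q)v[1](1-Q)\leq1$.
The new row has entries in $\cR$, since $Q\in\cR$.
Finally, $\chi_2(z)\geq z-\frac38\geq v^\sharp[1]-2v^\sharp[Q]-\frac38$.
So the mean of $T$ in case (B) is at least $h-2\Phi(Q)-\frac38$, and the estimate follows.

(2) Let $(w,p')$ be a pair and $q$ a positive contraction with $p'q=q$.
Then $\chi_i(p')q=q$ for all $i$.
Hence later moves preserve both the relation $p'q=q$ and the element $w[q]$, and $q$ lies below the final version of $p'$.
After a move (A) this applies to the elements $q=\chi_3(p_j)^2$ in the definition of $Q$.
After a move (B) it applies to $q=\chi_2(z)$ and the new pair.
So, in terms of the final packing, every test element is dominated by
\[\Gamma=\Phi\Big(\sum_jw_j[p_j]\Big)+\sum_jv^{(j)}[p_j],\]
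where $v^{(j)}$ is the value of $v$ with which the $j$-th pair was created.
By \eqref{traces}, $\varrho(\Gamma)\leq2N\sum_j\varrho(p_j)\leq2Nd_\varrho(p)$.
Moreover $\varrho(w_j[1])\geq\varrho(w_j[p_j^{1/n}])\geq\frac N8\varrho(p_j^{1/n})$ for all $n$.
The last inequality of the lemma follows, since $\sum_jw_j[1]$ is a contraction in the hereditary subalgebra generated by $\E\,v[1]$.
\end{proof}

\begin{proposition}\label{packing}
There is $K\in\mathbb{N}$, depending only on $d$, with the following property.
If $\pi$ is $d$-tame and $v$ is smooth, then there is $y\in(A\otimes\K)_+$ such that for all $\varrho\in T(A)$
\[N\,d_\varrho(y)\leq K\,d_\varrho\big(\pi(\E\,v[1])\big),\qquad d_\varrho\big(\pi((h-\tfrac78)_+)\big)\leq KN\,d_\varrho(y).\]
\end{proposition}

\begin{proof}
Let $k\geq2$ and $q\geq1$ be integers, to be chosen below.
We run $k$ packings in parallel, all initially empty, together with a contraction $S\in\cV$, initially $S_0=\chi_6(h)$.
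In one \emph{round}, every packing makes a move, independently of the others.
If $T_1,\ldots,T_k$ are the test elements, we replace $S$ by
\[\tilde S=YS,\qquad\text{where }\ Y=1-\chi_4\Big(k^4\sum_iST_iS^*\Big).\]

\medskip
\emph{Step 1: The decay of $S$.}
Fix a tracial state $\tau$ on $\cU$, and put $B=(S^*S-\frac12)_+$ and $\tilde B=(\tilde S^*\tilde S-\frac12)_+$.
Let $P$ be the support projection of $\tilde B$ in the von Neumann algebra generated by the GNS-representation of $\cV$ for $\tau$.
Since $\tilde S^*\tilde S\leq S^*S$, we have $\tilde B\leq PBP$. Also $P\leq2\tilde S^*\tilde S$.

Consider the positive contractions $T_i'=\frac12(T_i+1-\chi_5(h))$.
Lemma \ref{moves} gives $\E\,T_i'\geq\frac1{24}$.
By independence, $\Pi=(1-T_1')\cdots(1-T_k')$ therefore satisfies $\E\,\Pi\Pi^*\leq(\frac{23}{24})^k$.
On the other hand $S(1-\chi_5(h))=0$, so
\[\|T_i'P\|^2\leq\|T_i'^{1/2}PT_i'^{1/2}\|\leq2\|\tilde ST_i'\tilde S^*\|=\|YST_iS^*Y\|\leq k^{-4}.\]
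Thus $\|P-\Pi P\|\leq\frac1k$, and
\[\tau(\tilde B^q)^{1/2q}\leq\|B^{1/2}P\|_{2q}\leq\|B^{1/2}\Pi\|_{2q}+\tfrac1k\|B^{1/2}\|_{2q}.\]
By Jensen's trace inequality (\cite{BK90}), $\|B^{1/2}\Pi\|_{2q}^{2q}=\tau((\Pi^*B\Pi)^q)\leq\tau(\Pi^*B^q\Pi)$.
Taking expectations, we find an outcome of the round for which
\begin{equation}\label{decay}
\tau(\tilde B^q)\leq4^q\big((\tfrac{23}{24})^k+k^{-2q}\big)\,\tau(B^q).
\end{equation}

\medskip
\emph{Step 2: The choice of constants.}
Let $R$ be the largest value of $L$ on $v$, on $S$ and, for each of the $k$ packings, on the concatenated row $(w_1,w_2,\ldots)$ and on $\bigoplus_jp_j$.
All of these are contractions.
A move consists of a bounded number of operations on them, regardless of $N$ and of the length of the list.
So by Lemma \ref{calculus} a round multiplies $R$ by at most $k^D$, where $D$ depends only on $d$.
Put $q=3dD$, and choose $k$ so large that the factor in \eqref{decay} is at most $k^{-5dD}$.
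Since $\chi_5(S^*S)^2\leq8^qB^q$, Lemma \ref{transfer} applies to the set of all elements $\chi_5(S^*S)$ which can occur.
Hence there is a finite sequence of outcomes, producing $S_0,S_1,\ldots,S_J$, such that
\[\|\pi(S_J^*S_J)\|\leq\tfrac34.\]

\medskip
\emph{Step 3: The ranks.}
For this sequence, let $p$ be the direct sum of all the $p_j$ in the $k$ final packings, and let $y=\pi(p)$.
Let $\Gamma$ be the sum of the $k$ elements given by Lemma \ref{moves}(2).
Fix $\varrho\in T(A)$ and regard it as a trace on $\cV$ by means of $\pi$.
The lemma gives $Nd_\varrho(y)\leq8k\,d_\varrho(\E\,v[1])$ and $\varrho(\Gamma)\leq2Nd_\varrho(y)$.

In each round we have $\sum_iT_i\leq\Gamma$.
With $W=(1-Y^2)^{1/2}$, the definition of $Y$ thus yields $W^2\leq2k^4\,WS\Gamma S^*W$.
Since $S^*S-\tilde S^*\tilde S=S^*W^2S$, we get
\[\varrho(S^*S-\tilde S^*\tilde S)\leq\varrho(W^2)\leq2k^4\varrho\big(\Gamma^{1/2}(S^*S-\tilde S^*\tilde S)\Gamma^{1/2}\big).\]
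Summing over all rounds gives $\varrho(S_0^2-S_J^*S_J)\leq2k^4\varrho(\Gamma)$.
Finally, for $z=(h-\frac78)_+^{1/n}$ we have $S_0z=z$, and hence $\pi(z(S_0^2-S_J^*S_J)z)\geq\frac14\pi(z^2)$.
Letting $n\rightarrow\infty$ shows
\[d_\varrho\big(\pi((h-\tfrac78)_+)\big)\leq8k^4\varrho(\Gamma)\leq16k^4N\,d_\varrho(y).\]
So $K=16k^4$ has the required property.
\end{proof}

\begin{theorem}\label{divisibility}
There is $n\in\mathbb{N}$, depending only on $d$, with the following property.
Let $a\in(A\otimes\K)_+$ be such that $\overline{a(A\otimes\K)a}$ has no non-zero finite-dimensional representation.
Then for all $M\in\mathbb{N}$ and $\epsilon>0$ there is $y\in(A\otimes\K)_+$ with
\[M[y]\leq[a]\qquad\text{and}\qquad[(a-\epsilon)_+]\leq nM[y]\qquad\text{in }\Cu(A).\]
\end{theorem}

\begin{proof}
Let $m$ and $K$ be as in Theorem \ref{comparison} and Proposition \ref{packing}, and put $N=mKM$.
Let $a_0=(a-\epsilon)_+$, and let $a_1\in C^*(a)$ be a positive contraction with $a_1a_0=a_0$.
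The bidual of $E=\overline{a(A\otimes\K)a}$ has no finite type I summand, so it contains a unital system of $N\times N$ matrix units $e_{\alpha\beta}$.
By Kaplansky's density theorem, the row $(e_{11},\ldots,e_{N1})$ is the strong-$*$ limit of a net of rows $v$ over $E$ of norm less than $1$.
Along this net $v[v^\sharp[1]]\rightarrow1$ strongly, so $a_1(1-v[v^\sharp[1]])a_1\rightarrow0$ weakly in $E$.
By the Hahn-Banach theorem, some convex combination of these elements has norm less than $\frac1{20}$.

We regard this convex combination as a random row and apply Lemma \ref{lifting}.
This gives a $d$-tame $\pi$ and a smooth random contractive row $v$ with $\pi(\E\,v[1])\precsim a$ and $a_0\pi(h)a_0\geq\frac9{10}a_0^2$.
In particular $a_0\precsim\pi((h-\frac78)_+)$.
The element $y$ of Proposition \ref{packing} then satisfies
\[mM\,d_\varrho(y)\leq d_\varrho(a),\qquad m\,d_\varrho(a_0)\leq m^2K^2M\,d_\varrho(y)\qquad(\varrho\in T(A)).\]
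By Theorem \ref{comparison}, the claim holds with $n=m^2K^2$.
\end{proof}

\section{Nuclear dimension of $C^*$-algebras of polynomial growth}\label{section main}

We now put the two preceding sections together. From here on $A$ need not be unital.
Recall that $\Cu(A)$ has \emph{$m$-comparison} if $x\leq y_0+\cdots+y_m$ whenever for each $j$ there is $k$ with $(k+1)x\leq ky_j$.
It is \emph{$n$-almost divisible} if for all $x'\ll x$ and all $k$ there is $y$ with $ky\leq x$ and $x'\leq(k+1)(n+1)y$.
Pureness is the case $m=n=0$.
By the dimension reduction theorem of Antoine, Perera, Thiel and Vilalta (\cite{APTV24}), any $C^*$-algebra which has both properties for some $m$ and $n$ is pure.
An \emph{elementary subquotient} is a non-zero ideal in a quotient which is isomorphic to the compact operators on some Hilbert space.

\begin{theorem}\label{pure}
Let $A$ be a $C^*$-algebra with weak rapid decay of order $d$.
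Then $\Cu(A)$ has $m$-comparison, where $m$ depends only on $d$.
If $A$ has no elementary subquotients, then $A$ is pure.
\end{theorem}

\begin{proof}
We apply the previous results to the unitization, whose Cuntz semigroup contains $\Cu(A)$ as a hereditary subsemigroup.
If $x$ and $y_0,\ldots,y_m$ are as in the definition of $m$-comparison, then $m\,d_\varrho(x)\leq d_\varrho(y_0+\cdots+y_m)$ for all $\varrho$.
So the first claim follows from Theorem \ref{comparison}.

If $\overline{a(A\otimes\K)a}$ has a non-zero finite-dimensional representation, then $a$ has finite non-zero rank in some irreducible representation of $A\otimes\K$.
This produces an elementary subquotient of $A\otimes\K$, and hence of $A$.
In the absence of these, Theorem \ref{divisibility} therefore applies to every $a\in(A\otimes\K)_+$.
Thus $\Cu(A)$ is $n$-almost divisible, and $A$ is pure by \cite{APTV24}.
\end{proof}

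To pass to nuclear dimension we quote two results on separable, nuclear $C^*$-algebras $A$.
\begin{enumerate}
\item[(i)] If $A$ is pure, then $A\cong A\otimes\mathcal{Z}$.
\item[(ii)] If $A\cong A\otimes\mathcal{Z}$, then $\nucdim(A)\leq1$.
\end{enumerate}
For simple $A$, statement (i) is contained in both \cite{EHSSTW26} and \cite{OAI26a}, and (ii) is proved in \cite{CETWW21} and \cite{CE20}.
In general they are due to the preprints \cite{OAI26a} and \cite{OAI26b}, respectively.
The former asks for almost unperforation and full almost divisibility.
Pure algebras are almost divisible without any approximation: their Cuntz semigroup is a module over $\Cu(\mathcal{Z})$ by \cite[Section 7.3]{APT18}, so for all $x$ and $k$ there is $y$ with $ky\leq x\leq(k+1)y$.

\begin{theorem}\label{main}
Let $A$ be a separable $C^*$-algebra of polynomial growth without elementary subquotients.
Then $A$ is nuclear and $\mathcal{Z}$-stable, and $\nucdim(A)=1$ unless $A$ is an AF-algebra.
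In particular, every simple, separable $C^*$-algebra with a dense $*$-subalgebra of finite Gelfand-Kirillov dimension has nuclear dimension at most $1$.
\end{theorem}

\begin{proof}
If $\dim V^n$ grows polynomially, then $C^*(V)$ is nuclear by \cite{KV92}.
Nuclearity is a local property, so $A$ is nuclear.
By Proposition \ref{growth} and Theorem \ref{pure} it is pure.
Now (i) and (ii) apply, and the separable $C^*$-algebras of nuclear dimension $0$ are exactly the AF-algebras (\cite[Remarks 2.2]{WZ10}).
For the last statement, note that a simple $C^*$-algebra with an elementary subquotient is itself elementary, and hence AF.
\end{proof}

Under the UCT there is a converse, so that growth singles out the stably finite part of the classifiable class.

\begin{corollary}\label{classifiable}
Let $A$ be a unital, simple, separable, infinite-dimensional $C^*$-algebra in the UCT-class.
Then $A$ has polynomial growth if and only if it is nuclear, $\mathcal{Z}$-stable and stably finite.
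In this case its growth has degree at most $3$.
\end{corollary}

\begin{proof}
Assume polynomial growth. By Theorem \ref{main} it remains to find a tracial state.
For $V$ as in the definition and a non-zero vector $\xi$ in a unital representation of $A$, we have $\liminf_n\dim V^{n+1}\xi/\dim V^n\xi=1$.
The normalized traces of the compressions to the spaces $V^n\xi$ thus accumulate at a state on $A$ which is tracial on $C^*(V)$.
As $C^*(V)$ approximates larger and larger finite sets, these states accumulate at a trace.

Conversely, a nuclear, $\mathcal{Z}$-stable, stably finite $A$ is covered by classification (\cite{GLN20}, \cite{EGLN25}, \cite{TWW17}, \cite{CETWW21}).
It is therefore isomorphic to one of the models of \cite[Section 13]{GLN20}, see also \cite{Li20}.
These are inductive limits of algebras of the form
\[\{(f,g)\in C([0,1],E)\oplus F:\ f(0)=\beta_0(g),\ f(1)=\beta_1(g)\}.\]
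Here $E$ is finite-dimensional, the $\beta_i\colon F\rightarrow E$ are $*$-homomorphisms, and $F$ is a finite direct sum of algebras $PM_n(C(Z))P$ over finite polyhedra $Z$ of dimension at most $3$.
After a small perturbation the projections $P$ are semialgebraic, and then the pairs of semialgebraic functions form a dense $*$-subalgebra.
The matrix entries of finitely many such pairs map each polyhedron onto a set whose real Zariski closure has dimension at most $3$.
So these pairs generate an algebra of at most cubic growth, and the same holds for its image in $A$.
\end{proof}

For algebras with rapid decay, Theorem \ref{pure} has the following consequence, which does not depend on (i) or (ii).

\begin{corollary}\label{groups}
Let $A$ be a finitely generated, unital $C^*$-algebra which has rapid decay with respect to a tracial state.
Then every simple, infinite-dimensional quotient of $A$ is pure.
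If $A$ itself is simple, it has strict comparison and stable rank one.
This applies to $A=C^*_r(\Gamma,\sigma)$ for every finitely generated group $\Gamma$ with rapid decay and every $2$-cocycle $\sigma$.
\end{corollary}

\begin{proof}
Weak rapid decay passes to quotients, so the first claim follows from Theorem \ref{pure}.
The second is clear for matrix algebras.
Otherwise $A$ is pure and stably finite.
Almost unperforation is strict comparison with respect to quasitraces, and simple, separable, stably finite, pure $C^*$-algebras have stable rank one by \cite{Lin25}.
Finally, $\|\lambda_\sigma(f)\|\leq\|\lambda(|f|)\|$ for finitely supported functions $f$ on $\Gamma$.
So $C^*_r(\Gamma,\sigma)$ inherits rapid decay with respect to its canonical trace.
\end{proof}

Nothing in the argument refers to a group.
For instance, Corollary \ref{groups} applies equally to the reduced $C^*$-algebras of finitely generated, unimodular discrete quantum groups with rapid decay (\cite{Ver07}).
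Read in the other direction, Theorem \ref{pure} says that a non-elementary simple $C^*$-algebra which is not pure has neither polynomial growth nor rapid decay, however its generators are chosen.

\begin{remark}
It is essential that a single $d$ serves for all finite subsets.
The example of Toms (\cite{Tom08}) is a simple inductive limit of matrix algebras over finite polyhedra.
Each of its finite subsets is therefore close to a subalgebra of polynomial growth of some degree, and yet its Cuntz semigroup is not almost unperforated.
\end{remark}

\begin{remark}
Two questions remain open here.
In the presence of elementary subquotients we obtain $m$-comparison, but no bound for the nuclear dimension in terms of the degree of growth. The algebras $C([0,1]^d)$ show that such a bound would have to be at least $d$.
We also do not know whether polynomial growth implies the UCT, which would allow one to drop this hypothesis from the forward implication of classifiability in Corollary \ref{classifiable}.
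\end{remark}

\end{document}
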